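\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\CH}{{\rm CH}}
\newcommand{\hCH}{\widehat{\rm CH}{}}
\newcommand{\Griff}{{\rm Griff}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Spec}{{\rm Spec\,}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sU}{{\mathcal U}}
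\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\fg}{{\mathfrak g}}

\begin{document}

\title{Chow Groups Modulo $\ell$ in Characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over an algebraically closed field of
characteristic $p>0$, and let $\ell\neq p$ be a prime. We show that
$\CH^2(E^3)/\ell$ is infinite exactly when $j(E)$ is transcendental over
$\F_p$. Thus the finiteness of Chow groups modulo $\ell$, disproved in
characteristic zero by C.~Schoen \cite{Sch3} and, for all $\ell$, by
B.~Totaro \cite{To}, fails over every algebraically closed field of
characteristic $p$ which is not algebraic over $\F_p$. More generally,
$\CH^2/\ell$ is infinite for every abelian threefold with a Tate
parametrization over a local field of characteristic $p$, both over the
local field and over each of its extensions. This covers the Jacobian of
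the generic curve of genus three. We also obtain fourfolds in
characteristic $p$ with infinite $\ell$-torsion in $\CH^3$.
\end{abstract}

\maketitle

\section{Tate parametrizations and symbols}\label{Tate}

Fix a prime $p$, a power $r$ of $p$, and a prime $\ell\ne p$; either prime
may be $2$. The letter $n$ always stands for a power of $\ell$, and $R$ for
$\Z/n$. Cohomology is \'etale cohomology.

Let $F=\F_r((t))$, with valuation $v$. We set $k=\bar\F_r$ and
$\breve F=k((t))$, choose an algebraic closure $\Omega$ of $\breve F$, and
let $I=\Aut(\Omega/\breve F)$. We fix a generator of $\Z_\ell(1)$, and use
it to omit Tate twists over fields containing $k$. If $L$ is such a field,
$(a)\in H^1(L,R)$ is the Kummer class of $a\in L^*$. We also fix a
compatible system of roots $t^{1/n}$, and let $\chi:I\to\Z_\ell$ be the
Kummer character of $t$. It is surjective, and $H^1(I,R)=R\chi$.

Let $M$ be a free abelian group of rank three, with dual $M^\vee$. By a
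{\em period pairing} on $M$ we mean a symmetric bimultiplicative map
\[
q:M\times M\to t^\Z\cdot(1+t\F_r[[t]])
\]
such that $Q:=v\circ q$ is positive definite. It embeds $M$ as a lattice in
the torus $\Hom(M,\G_m)$. The quotient is a principally polarized abelian
threefold $A_M$ over $F$ \cite[Chapter III]{FC}, and for each complete
valued extension $L$ of $F$ we have the Tate parametrization
\[
\pi:\Hom(M,L^*)\to A_M(L).
\]

Call an abelian threefold $X$ over $F$ {\em totally degenerate} if the
identity component of the special fiber of its N\'eron model is a split
torus. Such an $X$ is isogenous over $F$ to some $A_M$. Indeed, $X$ is the
quotient of a split torus by a lattice $M$. A polarization maps $M$ into
the character group, and so gives an isogeny from $X$ to the quotient of
$\Hom(M,\G_m)$ defined by a symmetric pairing $M\times M\to F^*$ with
positive definite valuation. Raising to the power $r-1$ is a further
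isogeny, which turns this into a period pairing.

Let $A=A_M$. Each element of $1+t\F_r[[t]]$ has a unique $n$th root in this
group, so the periods have compatible $n$th roots. These split the Tate
module:
\begin{equation}\label{Split}
T:=T_\ell A=(M^\vee\otimes\Z_\ell)\oplus(M\otimes\Z_\ell),
\end{equation}
where the first summand is the Tate module of the torus. An element
$g\in I$ acts by $1+\chi(g)\nu$, with
\[
\nu(M^\vee)=0,\qquad \nu(m)=Q(m,-)\in M^\vee\quad\text{for }m\in M.
\]
A Frobenius element of $F$ fixing all the $t^{1/n}$ acts by $r$ on the
first summand and by $1$ on the second. In particular, both summands are
isotropic for the Weil pairing. Between the two, the Weil pairing is the
natural duality, up to sign. We identify $H^i(A_\Omega,R)$ with
$\Hom(\bigwedge^iT,R)$.

We will evaluate cohomology classes at points with values in a field
\[
L=k((w_1))\cdots((w_s))((t)).
\]
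The finite extensions of $\breve F$ have the form $k((t'))$, so
$L_\Omega:=L\otimes_{\breve F}\Omega$ is a field, the union of the fields
$k((w_1))\cdots((w_s))((t'))$. The ring $H^*(L,R)$ is the exterior algebra
on $(t),(w_1),\ldots,(w_s)$, and $H^*(L_\Omega,R)$ is the exterior algebra
on $(w_1),\ldots,(w_s)$.

For $u\in\Hom(M,L^*)$, the $A[n]$-torsor of $n$th roots of $\pi(u)$ is
induced from the torsor of $n$th roots of $u$. Thus, if
\[
(u(m))=x_0(m)\,(t)+\sum_{i=1}^s x_i(m)\,(w_i),\qquad x_i\in M^\vee,
\]
then pull-back by $\pi(u):\Spec L_\Omega\to A_\Omega$ is given on $H^1$ by
\begin{equation}\label{Pull}
\pi(u)^*\theta=\sum_{i=1}^s\theta(x_i)\,(w_i),\qquad\theta\in\Hom(T,R).
\end{equation}

Fix a basis $m_1,m_2,m_3$ of $M$, with dual basis $m_i^\vee$. Letting $\nu$
act on $\bigwedge^3T$ as a derivation, we set
\[
\sigma=m_1^\vee\wedge m_2^\vee\wedge m_3^\vee,\qquad
\tau=\nu(m_1\wedge m_2\wedge m_3).
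\]

\begin{lem}\label{Dense}
If $\alpha\in H^3(A_\Omega,R)$ vanishes on a non-empty Zariski open subset,
then $\alpha(\sigma)=0$.
\end{lem}

\begin{proof}
Take $s=3$, and define $u$ by $u(m_i)=w_i$. We claim that $\pi(u)$ lies on
no proper closed subset $D$ of $A_\Omega$. Choose a finite extension
$k((t'))$ over which $D$ is defined, and let $\sA$ be the semi-abelian
model of $A$ over $k[[t']]$, with special fiber $\Hom(M,\G_m)$. The closure
of $D$ in $\sA$ meets the special fiber in dimension at most two. As the
$w_i$ are $t'$-adic units, $\pi(u)$ extends to an integral point of $\sA$
with reduction $(w_1,w_2,w_3)$. This is the generic point of the special
fiber, which proves the claim.

It follows that $\pi(u)^*\alpha=0$. On the other hand, \eqref{Pull} gives
\[
\pi(u)^*\alpha=\alpha(\sigma)\cdot(w_1)\cup(w_2)\cup(w_3),
\]
and the symbol on the right has order $n$ in $H^3(L_\Omega,R)$.
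\end{proof}

Choose a finitely generated field $K\subset F$, and a model over $K$ of $A$
with its polarization. Let $\bar K$ be the algebraic closure of $K$ in
$\Omega$, and write $\bar A=A_{\bar K}$, $G=\Aut(\bar K/K)$ and
$V=T\otimes\Q_\ell$. We use the same letter for an element of $I$ and its
image in $G$. Finally, we fix an auxiliary prime $\ell'$ different from $p$
and $\ell$.

\begin{lem}\label{Lie}
\begin{enumerate}
\item A subspace of $\bigwedge^3V$ which contains $\sigma$ and is stable
under an open subgroup of $G$ also contains $\tau$.
\item There is an element $h_0\in G$ which acts trivially on $T_{\ell'}A$,
and acts on $T$ by a scalar of infinite order.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\fg\subset\End(V)$ be the Lie algebra of the image of $G$. By the
description of inertia and Frobenius, $\fg$ contains $\nu$ and the
projector $\varepsilon$ onto the first summand of \eqref{Split}.

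The rational Tate module of an abelian variety over a finitely generated
field of characteristic $p$ is a semi-simple Galois module. This is the
theorem of Yu.~Zarhin and S.~Mori; see \cite{Za}, which includes $p=2$.
Hence $\fg$ is reductive. The nilpotent element $\nu=[\varepsilon,\nu]$
lies in $[\fg,\fg]$, so the Jacobson--Morozov theorem gives a
$\nu'\in\fg$ with $[[\nu,\nu'],\nu]=2\nu$. As $\nu^2=0$, this says that
$\nu\nu'\nu=\nu$.

The element $(1-\varepsilon)\nu'\varepsilon$ satisfies the same equation.
It lies in $\fg$, being an eigencomponent of $\nu'$ for
${\rm ad}\,\varepsilon$. We may therefore assume that $\nu'$ is zero on $M$
and is inverse to $\nu$ on $M^\vee$. Then $\nu(\nu')^3\sigma$ is a non-zero
multiple of $\tau$, whence (1).

In addition, $[\nu,\nu']=2\varepsilon-1$, so $\fg$ contains the identity.
Thus some element of $G$ acts on $T$ by a scalar in $1+\ell^2\Z_\ell$
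different from $1$. Its pro-$\ell$ component acts on $T$ by the same
scalar. This component acts on $T_{\ell'}A$ with finite order, because
$\GL_6(\Z_{\ell'})$ has an open pro-$\ell'$ subgroup. A power of it
satisfies (2).
\end{proof}

\begin{rem}
For products of very general elliptic curves, the idea of degenerating to a
torus in order to see that a cup product survives at the generic point is
due to O.~Gabber \cite{Ga}. In \cite{EL}, H.~Esnault and M.~Levine use the
Tate parametrization to evaluate cup products on a product of two complex
elliptic curves as symbols. We use this technique both in
Lemma~\ref{Dense} and in Proposition~\ref{Local} below.
\end{rem}

\section{The Abel--Jacobi map and divisibility}\label{AJ}

Let $\sZ$ be the $\Z_\ell$-module of codimension two cycles on $\bar A$
with $\Z_\ell$-coefficients whose class in $H^4(\bar A,\Z_\ell(2))$ is
zero. Take $z\in\sZ$, and let $Z$ be a $G$-stable closed subset of pure
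dimension one containing its support. By purity, we have the exact
sequence, with coefficients $\Z_\ell(2)$,
\[
0\to H^3(\bar A)\to H^3(\bar A\setminus Z)\to H^4_Z(\bar A)\to H^4(\bar A).
\]
Choose $\tilde z\in H^3(\bar A\setminus Z)$ lifting the class of $z$. On
the stabilizer $G_z$ of $z$, which is open in $G$, we have the continuous
cocycle
\[
\kappa_z(g)=g\tilde z-\tilde z\in H^3(\bar A,\Z_\ell(2))
=\Hom({\textstyle\bigwedge^3}T,\Z_\ell(2)).
\]
Its class is the $\ell$-adic Abel--Jacobi invariant of $z$
\cite[\S9]{Ja}.

Let $N\subset G$ be the subgroup acting trivially on both $T$ and
$T_{\ell'}A$. By the Weil pairing, $N$ acts trivially on $\Z_\ell(1)$, hence
on $H^3(\bar A,\Z_\ell(2))$. The restriction of $\kappa_z$ to $N\cap G_z$
is therefore a homomorphism, independent of the choices. Taking an integer
$a\ge1$ with $g^a\in G_z$ for all $g\in N$, we define
\[
c_z:N\to H^3(\bar A,\Q_\ell(2)),\qquad c_z(g)=\frac1a\,\kappa_z(g^a).
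\]
This function is bounded, independent of $a$, and $\Z_\ell$-linear in $z$.
The cocycle relation gives
\begin{equation}\label{Equiv}
c_z(hgh^{-1})=h\,c_z(g)\qquad\text{for }h\in G_z.
\end{equation}
Writing $|\cdot|$ for the $\ell$-adic absolute value on
$\Q_\ell(2)\cong\Q_\ell$, we have two semi-norms on $\sZ$:
\[
\|z\|_\sigma=\sup_{g\in N}|c_z(g)(\sigma)|,\qquad
\|z\|_\tau=\sup_{g\in N}|c_z(g)(\tau)|.
\]
For a variety $Y$, we set $\hCH^2(Y)=\varprojlim_n\CH^2(Y)/n$.

\begin{lem}\label{NormLem} Let $z$ be an element of $\sZ$.
\begin{enumerate}
\item If $z$ vanishes in $\hCH^2(\bar A)$, then $\|z\|_\sigma=0$.
\item If $\|z\|_\sigma=0$, then $\|z\|_\tau=0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), fix $n$. Modulo $n$, the cycle $z$ is a sum of divisors of
rational functions on surfaces in $\bar A$. Let $D$ be the union of $Z$ and
these surfaces. The class of $z$ in $H^4_D(\bar A,R(2))$ is zero, so the
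reduction of $\tilde z$ modulo $n$ agrees on $\bar A\setminus D$ with a
class $\alpha\in H^3(\bar A,R(2))$.

Take $g\in N\cap G_z$. Since $g\alpha=\alpha$, the reduction of
$\kappa_z(g)$ vanishes outside $D\cup gD$. By Lemma~\ref{Dense},
$\kappa_z(g)(\sigma)$ is divisible by $n$. As $n$ is arbitrary, this proves
(1).

For (2), the annihilator of $c_z(N)$ in $\bigwedge^3V$ is stable under
$G_z$, by \eqref{Equiv}. If it contains $\sigma$, then it contains $\tau$,
by Lemma~\ref{Lie}(1).
\end{proof}

\begin{prop}\label{Crit}
Let $z_i$ be a sequence in $\sZ$ such that $\|z_i\|_\tau\neq0$ and
$\|z_i\|_\sigma/\|z_i\|_\tau$ tends to zero. Then the $z_i$ generate a
$\Z_\ell$-submodule of infinite rank in $\hCH^2(\bar A)$.
\end{prop}

\begin{proof}
Let $U$ be the span of the $z_i$ in
$\hCH^2(\bar A)\otimes_{\Z_\ell}\Q_\ell$. By Lemma~\ref{NormLem}, both
semi-norms pass to $U$, and further to the quotient $U'$ of $U$ by the null
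space of $\|\cdot\|_\sigma$. On $U'$, the semi-norm $\|\cdot\|_\sigma$ is a
norm. If $U'$ had finite dimension, every semi-norm on $U'$ would be
bounded by a constant multiple of this norm. This contradicts the
hypothesis.
\end{proof}

\section{The tetrahedral curve}\label{Tetra}

In this section we construct the cycles, and compute their Abel--Jacobi
invariants on the inertia group.

Let $\Gamma$ be the complete graph on the vertices $0,1,2,3$, and let
$\Lambda=H_1(\Gamma,\Z)$. The coefficient of an oriented edge $e=ab$ is a
linear form $x_e\in\Lambda^\vee$. We use the basis of $\Lambda$ given by
the circuits
\begin{gather*}
\gamma_1:0\to2\to3\to1\to0,\qquad \gamma_2:0\to3\to2\to1\to0,\\
\gamma_3:2\to1\to3\to2.
\end{gather*}
In terms of the dual basis $y_1,y_2,y_3$, we have
\begin{equation}\label{Edges}
\begin{aligned}
x_{02}&=y_1,&x_{03}&=y_2,&x_{10}&=y_1+y_2,\\
x_{21}&=y_2+y_3,\quad&x_{31}&=y_1-y_3,\quad&x_{23}&=y_1-y_2-y_3.
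\end{aligned}
\end{equation}
From these formulas, the six forms $x_e\otimes x_e$ are a $\Z$-basis of the
symmetric bilinear forms on $\Lambda$. Thus a real symmetric bilinear form
can be written uniquely as $Q=\sum_e\lambda_e\,x_e\otimes x_e$. With
$Q_{ij}=Q(\gamma_i,\gamma_j)$, one finds
\begin{equation}\label{Length}
\lambda_{02}=Q_{11}-Q_{12}+2Q_{13}-Q_{23}+Q_{33}.
\end{equation}
We call $Q$ {\em tetrahedral} if all six $\lambda_e$ are positive.

For the rest of this section, $q$ is a period pairing on $\Lambda$ with
$Q=v\circ q$ tetrahedral, and $B=A_\Lambda$.

\begin{lem}\label{Jac}
The polarized variety $B$ is the Jacobian of a smooth curve $C$ of genus
three over $F$. The curve $C$ has a stable model whose special fiber is a
union of four lines $C_0,\ldots,C_3$ with dual graph $\Gamma$. The node $e$
has thickness $\lambda_e$, and $\pi$ is the usual uniformization of the
Jacobian by the torus with character group $H_1(\Gamma,\Z)$.
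\end{lem}

\begin{proof}
Four lines in general position in $\P^2_{\F_p}$ form a stable curve of genus
three with dual graph $\Gamma$. Its universal equicharacteristic
deformation has as base the ring $S=\F_p[[t_e]]$ in six variables, where
$t_e$ smooths the node $e$. By \cite[Chapter III, \S8]{FC}, the polarized
Jacobian of this deformation is the quotient of $\Hom(\Lambda,\G_m)$
defined by a symmetric pairing which agrees up to units with
$\prod_et_e^{x_e\otimes x_e}$. Since the $x_e\otimes x_e$ are a basis, the
pairing is $\prod_e(c_et_e)^{x_e\otimes x_e}$ for some $c_e\in S^*$.

Similarly, $q=\prod_eq_e^{x_e\otimes x_e}$, with $v(q_e)=\lambda_e>0$. The
$c_et_e$ are again coordinates on $S$, so there is a continuous
homomorphism $S\to\F_r[[t]]$ sending $c_et_e$ to $q_e$. We take $C$ to be
the generic fiber of the pull-back of the universal curve. The
uniformization is compatible with this base change.
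\end{proof}

Choose a point of $C(\breve F)$ reducing to a smooth point of the special
fiber on $C_0$, and let $f:C_{\breve F}\to B_{\breve F}$ be the
Abel--Jacobi map with this base point. We recall its analytic description
(\cite{MD}; see also \cite{BR}). The map $f$ lifts to a map $u$ from the
Schottky cover of $C$ to $\Hom(\Lambda,\G_m)$, equal to $1$ at a chosen lift
of the base point. For $\gamma\in\Lambda$, the valuation of the invertible
function $u(\gamma)$ has slope $x_e(\gamma)$ along each edge lying over
$e$. Such an edge has length $\lambda_e$. The opposite sign convention
would replace $u$ by $u^{-1}$, and makes no difference below.

Let $L=k((w))((t))$, and let $e=ab$ be an oriented edge. A local parameter
$w$ on $C_a$ at the node $e$ defines a $k((w))$-point of the smooth locus
of the special fiber. By Hensel's lemma, this lifts to a point
$P_e\in C(L)$. A path $e_1,\ldots,e_j$ from $0$ to $a$ in $\Gamma$
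determines a lift of $P_e$ to the Schottky cover; let
$u_e\in\Hom(\Lambda,L^*)$ be the value of $u$ there. The slope of an
invertible function along an edge equals the order, at the corresponding
node, of its normalized reduction. Hence $f(P_e)=\pi(u_e)$, with
\begin{equation}\label{Point}
(u_e(\gamma))=\Big(\sum_{i=1}^j\lambda_{e_i}x_{e_i}(\gamma)\Big)(t)
+x_e(\gamma)\,(w)\qquad\text{in }H^1(L,R).
\end{equation}

We need a version of the Ceresa cycle \cite{Ce} which involves no base
point. Let $\iota:C\to B$ be the map $P\mapsto[4P-K_C]$, where $K_C$ is a
canonical divisor, and set
\[
z=\iota_*[C]-[-1]_*\iota_*[C].
\]
This cycle is defined over $F$. It is homologically trivial, since $[-1]$
acts trivially on $H^4(B_\Omega,\Z_\ell(2))$. The construction of
\S\ref{AJ} gives a cocycle $\kappa_z$ on $I$. We put
\[
\xi=\gamma_1\wedge\gamma_2\wedge y_3\in{\textstyle\bigwedge^3}T_\ell B.
\]

\begin{prop}\label{Local}
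Suppose that $n$ divides $Q_{ij}$ for all $(i,j)\ne(3,3)$. Then $\xi$ is
$I$-invariant modulo $n$, and
\begin{equation}\label{NuXi}
\nu(\gamma_1\wedge\gamma_2\wedge\gamma_3)\equiv Q_{33}\,\xi\pmod n.
\end{equation}
Moreover, the homomorphism $I\to R$ sending $g$ to $\kappa_z(g)(\xi)$
equals $2^7Q_{33}\chi$, up to a unit of $R$.
\end{prop}

\begin{proof}
Modulo $n$ we have $\nu\gamma_1=\nu\gamma_2=0$ and
$\nu\gamma_3=Q_{33}y_3$, which gives the first two assertions.

For the last one we work over $\breve F$, and write $\doteq$ for equality
up to a unit of $R$. As $I$ has $\ell$-cohomological dimension one, the
Hochschild--Serre spectral sequence for $Y=B$, $C$ or $\Spec L$ reduces to
exact sequences
\begin{equation}\label{HS}
0\to H^1(I,H^{i-1}(Y_\Omega,R))\to H^i(Y,R)\to H^i(Y_\Omega,R)^I\to0.
\end{equation}
These are natural in $Y$, and compatible with cup products up to sign. In
particular, we have trace maps $\tr_B$ on $H^7(B,R)$ and $\tr_C$ on
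$H^3(C,R)$, with values in $H^1(I,R)$.

We first express our homomorphism as a triple product on $C$. In the basis
$y_1,y_2,y_3,\gamma_1,\gamma_2,\gamma_3$ of $B[n]$, take the coordinates of
$y_1$, $y_2$ and $\gamma_3$. By the hypothesis on $Q$, these three maps
$B[n]\to R$ are $I$-invariant. Pushing out the torsor $[n]:B\to B$ along
them gives classes $\beta_1,\beta_2,\beta_3\in H^1(B,R)$. For points $P$,
$P'$ of $B$ with values in any $\breve F$-scheme, we have
\begin{equation}\label{Add}
(P+P')^*\beta_i=P^*\beta_i+P'^*\beta_i,
\end{equation}
and for $u\in\Hom(\Lambda,L^*)$ we have
\begin{equation}\label{Kummer}
\pi(u)^*\beta_i=(u(\gamma_i)),\qquad i=1,2.
\end{equation}

Over $\Omega$, the $\beta_i$ are given, up to sign, by the Weil pairing
with $\gamma_1$, $\gamma_2$ and $y_3$. These three elements are mutually
orthogonal. The map $f^*$ identifies $H^1(C_\Omega,R)$ with
$\Hom(T_\ell B,R)$, and the cup product with the form dual to the Weil
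pairing. Hence
\begin{equation}\label{Isotropic}
f^*(\beta_i\cup\beta_j)\text{ vanishes in }H^2(C_\Omega,R).
\end{equation}

Let $\omega=\beta_1\cup\beta_2\cup\beta_3$. The Poincar\'e pairing with
$\omega$ on $H^3(B_\Omega,R)$ is evaluation at $\xi$, up to a unit. By
\cite[Lemma 9.4]{Ja}, the cycle class $\cl(z)\in H^4(B,R)$ is, up to sign,
the image under \eqref{HS} of the class of $\kappa_z$. Since
$[-1]^*\omega=-\omega$, the projection formula gives
\[
\kappa_z(-)(\xi)\doteq\tr_B(\cl(z)\cup\omega)=2\,\tr_C(\iota^*\omega).
\]
Now $\iota=4f+b$ for some $b\in B(\breve F)$, so
$\iota^*\beta_i=4f^*\beta_i+b^*\beta_i$ by \eqref{Add}. In the expansion of
$\iota^*\omega$, the terms with one constant factor have trace zero, by
\eqref{Isotropic}. Those with two or three constant factors vanish, since
$H^2(I,R)=0$. Thus
\[
\kappa_z(-)(\xi)\doteq2^7\,\tr_C(\eta\cup f^*\beta_3),\qquad
\eta:=f^*(\beta_1\cup\beta_2).
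\]

By \eqref{HS} and \eqref{Isotropic}, $\eta$ lies in
$H^1(I,\Hom(T_\ell B,R))$. Evaluating at an element $x\in\Lambda^\vee$,
which is $I$-invariant, gives a class $\eta(x)\in H^1(I,R)$, additive in
$x$. Cup product with $f^*\beta_3$ on $H^1(C_\Omega,R)$ is evaluation at
$\pm y_3$. Using \eqref{Edges}, we arrive at
\begin{equation}\label{TwoEdges}
\kappa_z(-)(\xi)\doteq2^7\eta(y_3)=2^7\big(\eta(x_{21})-\eta(x_{03})\big).
\end{equation}

It remains to compute $\eta(x_e)$ as a symbol. By \eqref{Pull} and
\eqref{Point}, the map
\[
P_e^*:H^1(C_\Omega,R)\to H^1(L_\Omega,R)=R\cdot(w)
\]
is evaluation at $x_e$. The naturality of \eqref{HS}, together with
\eqref{Kummer}, shows that
\[
\pm\,\eta(x_e)\cup(w)=P_e^*\eta=(u_e(\gamma_1))\cup(u_e(\gamma_2))
\]
in $H^2(L,R)$. This is a free $R$-module with generator $(t)\cup(w)$.

For $e=03$ we take the empty path in \eqref{Point}. Then
$(u_e(\gamma_1))=0$, so $\eta(x_{03})=0$. For $e=21$ we take the path $02$.
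Then $(u_e(\gamma_1))=\lambda_{02}(t)$ and $(u_e(\gamma_2))=(w)$, so
$\eta(x_{21})=\pm\lambda_{02}\chi$. Finally, $\lambda_{02}\equiv Q_{33}$
modulo $n$ by \eqref{Length}, and \eqref{TwoEdges} gives the result.
\end{proof}

\begin{rem}
The Ceresa cycle of the tropical curve $\Gamma$ was studied by I.~Zharkov
\cite{Zh}. The relation between the $\ell$-adic Ceresa class of a
degenerating curve and its dual graph is due to D.~Corey, J.~Ellenberg and
W.~Li \cite{CEL} over $\mathbb C((t))$. For curves with semi-stable
reduction, A.~Shnidman and N.~Sweeting \cite{SS} bound the order of the
Abel--Jacobi class of the modified diagonal from below by that of a
tropical class. Proposition~\ref{Local} is a computation of this kind, for
the one component which we need.
\end{rem}

\section{Infinite generation}

We return to an arbitrary $A=A_M$, with the notation of \S\ref{Tate} and
\S\ref{AJ}. Set $\delta=Q(m_3,m_3)$, a positive integer. We first find
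Jacobians isogenous to $A$ which satisfy the hypothesis of
Proposition~\ref{Local}.

\begin{lem}\label{Sub}
For each $n$ there is an embedding $\Lambda\subset M$, of index divisible
by no prime other than $\ell$ and $\ell'$, such that the restriction of $Q$
to $\Lambda$ is tetrahedral, and
\[
Q_{33}\equiv\delta,\qquad Q_{ij}\equiv0\ \text{ for }(i,j)\ne(3,3)\pmod n.
\]
\end{lem}

\begin{proof}
Let $\sU$ be the set of ordered bases of $M\otimes\R$ whose Gram matrix is
the matrix $(Q_{ij})$ of a tetrahedral form. It is open and stable under
$\R^*$. It is not empty, since all positive definite real forms of rank
three are isometric. As $\GL_3(\R)=\R^*\cdot\SL_3(\R)$, the elements of
$\SL(M\otimes\R)$ which carry $(nm_1,nm_2,m_3)$ into $\sU$ form a non-empty
open set.

The principal congruence subgroup of level $n$ in $\SL_3(\Z[1/\ell'])$ is
dense in $\SL_3(\R)$, because it contains the elementary matrices with
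off-diagonal entry in $n\Z[1/\ell']$. It therefore meets this open set.
Multiplying by a power of $\ell'$ congruent to $1$ modulo $n$, we obtain an
endomorphism $\rho\equiv1\pmod n$ of $M$, with determinant a power of
$\ell'$, such that
\[
(\gamma_1,\gamma_2,\gamma_3):=(n\rho m_1,\,n\rho m_2,\,\rho m_3)
\]
lies in $\sU$. This defines the required embedding.
\end{proof}

\begin{prop}\label{Rank}
The homologically trivial codimension two cycles on $A$ which are defined
over both $F$ and $\bar K$ generate a $\Z_\ell$-submodule of infinite rank
in $\hCH^2(\bar A)$.
\end{prop}

\begin{proof}
Take $h_0$ as in Lemma~\ref{Lie}(2), let $h=h_0^2$, and let $\mu\neq1$ be
the scalar by which $h$ acts on $T$. The number
\[
\Delta=2^7\delta^2(\mu-1)\in\Z_\ell
\]
is non-zero. Take any $n$ not dividing $\Delta$, and let $\Lambda\subset M$
be given by Lemma~\ref{Sub}. Its index $d$ is divisible by $n^2$ by
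construction. We restrict $q$ to $\Lambda$, and form $B$, $C$ and $z$ as in
\S\ref{Tetra}.

Since $dM\subset\Lambda$, the map $u\mapsto u^d|_\Lambda$ of tori induces
an isogeny $\phi:A\to B$ over $F$. It has degree $d^6$, and so is \'etale.
On the Tate modules \eqref{Split}, it sends $x\in M^\vee$ to
$d\cdot x|_\Lambda$, and $m\in M$ to $dm$. Thus $\phi$ pulls back the
polarization of $B$ to $d^2$ times that of $A$, and
\begin{equation}\label{Scale}
\phi_*\sigma=\pm d^4\,y_1\wedge y_2\wedge y_3,\qquad
\phi_*\tau=\pm d^2\,\nu(\gamma_1\wedge\gamma_2\wedge\gamma_3).
\end{equation}
We set $z_n=\phi^*z$.

Let $K'\subset F$ be the field of definition over $K$ of $\ker\phi$, and
let $G'\subset G$ be the corresponding open subgroup. Then $\phi$, $B$ and
the polarization of $B$ descend to $K'$. As only the primes $\ell$ and
$\ell'$ divide $d$, the group $G'$ contains $N$ and $h_0$.

By the Torelli theorem \cite[Theorem 12.1]{Mi}, an isomorphism of
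polarized Jacobians over $\Omega$ is induced, up to sign, by an isomorphism
of the curves. Since $\iota$ is canonical, each automorphism of $\Omega$
over $K'$ sends $z$ to $\pm z$. It follows that $z$ and $z_n$ are defined
over $\bar K$, and that the square of each element of $G'$ fixes $z$. In
particular $h$ fixes $z$, as does $I$. The cocycle $\kappa_z$ is defined on
the stabilizer of $z$ in $G'$, and pulls back to $\kappa_{z_n}$. Hence
\begin{equation}\label{Half}
c_{z_n}(g)=\tfrac12\,\kappa_z(g^2)\circ\phi_*\qquad\text{for }g\in N.
\end{equation}
As $\kappa_z$ is integral on $\bigwedge^3T_\ell B$, we see from
\eqref{Scale} that
\begin{equation}\label{Upper}
\|z_n\|_\sigma\le|d^4/2|.
\end{equation}

To bound $\|z_n\|_\tau$ from below, take $g\in I$ with $\chi(g)=1$, and let
$g_0=hgh^{-1}g^{-1}$. This element fixes $z$. It lies in $N$, because $h$
acts by scalars on $T$ and $T_{\ell'}A$. By the Weil pairing, $h$ acts on
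$\Z_\ell(1)$ by $\mu^2$, so it acts on $H^3(B_{\bar K},\Z_\ell(2))$ by
$\mu^{-3}\mu^4=\mu$. Applying $\kappa_z$ to the identity $hg=g_0gh$ gives
\[
\kappa_z(g_0)=(\mu-1)\kappa_z(g)-(g-1)\kappa_z(h).
\]
We evaluate at $\xi$ and reduce modulo $n$. The last term drops out, since
$g$ fixes $\xi$ modulo $n$ and acts trivially on $\Z_\ell(2)$. By
Proposition~\ref{Local}, it follows that
\[
\kappa_z(g_0)\big(\nu(\gamma_1\wedge\gamma_2\wedge\gamma_3)\big)
\equiv\delta(\mu-1)\,\kappa_z(g)(\xi)\pmod n,
\]
and that the right-hand side is a unit times $\Delta$ modulo $n$. As $n$
does not divide $\Delta$, the left-hand side has absolute value $|\Delta|$.
By \eqref{Scale} and \eqref{Half}, we have
\begin{equation}\label{Lower}
\|z_n\|_\tau\ge|d^2\Delta|.
\end{equation}

Combining \eqref{Upper} and \eqref{Lower} gives
\[
\|z_n\|_\sigma/\|z_n\|_\tau\le|d|^2/|2\Delta|\le|n|^4/|2\Delta|.
\]
Since $\Delta$ is independent of $n$, this tends to zero as $n$ runs
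through the powers of $\ell$. We conclude by Proposition~\ref{Crit}.
\end{proof}

For a smooth projective variety $Y$ over an algebraically closed field, we
let $\Griff^2(Y)$ be the group of codimension two cycles with trivial
$\ell$-adic class, modulo algebraic equivalence. We recall that the
algebraically trivial cycles form a divisible subgroup of $\CH^2(Y)$, and
that $\CH^2(Y)/n$ is unchanged by an extension of algebraically closed
fields \cite{Le}.

\begin{thm}\label{Main}
Let $X$ be a totally degenerate abelian threefold over $F=\F_r((t))$, and
let $\ell\ne p$ be a prime. Then $\CH^2(X_{F_1})/\ell$ is infinite for
every field $F_1\supset F$. If $F_1$ is algebraically closed, then
$\Griff^2(X_{F_1})/\ell$ and the unramified cohomology group
$H^3_{\rm nr}(X_{F_1},\Z/\ell)$ are infinite as well.
\end{thm}

\begin{proof}
Choose an isogeny $\psi:X\to A=A_M$ over $F$, and embed the compositum
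$F\bar K$ over $F$ in an algebraic closure $\bar F_1$ of $F_1$. We have the
$\Z_\ell$-linear map
\[
\hCH^2(X_{F_1})\xrightarrow{\psi_*}\hCH^2(A_{\bar F_1})\cong\hCH^2(\bar A).
\]
For each cycle $z$ of Proposition~\ref{Rank}, it sends $\psi^*z$ to
$(\deg\psi)z$. Its image therefore has infinite rank. If
$\CH^2(X_{F_1})/\ell$ were finite, then $\hCH^2(X_{F_1})$ would be a
finitely generated $\Z_\ell$-module, a contradiction.

Suppose that $F_1$ is algebraically closed. By the divisibility just
recalled, $\varprojlim_n\Griff^2(X_{F_1})/n$ maps to $\hCH^2(X_{F_1})$. The
cycles $\psi^*z$ are homologically trivial, so the same argument applies to
$\Griff^2$. The last assertion follows from the exact sequence of
S.~Bloch and A.~Ogus \cite{BO},
\[
H^3_{\rm nr}(X_{F_1},\Z/\ell)\to\CH^2(X_{F_1})/\ell\to H^4(X_{F_1},\Z/\ell),
\]
in which the group on the right is finite.
\end{proof}

\begin{cor}\label{Cube}
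Let $k_1$ be an algebraically closed field of characteristic $p$, and let
$\ell\ne p$ be a prime.
\begin{enumerate}
\item For an elliptic curve $E$ over $k_1$, the group $\CH^2(E^3)/\ell$ is
infinite if and only if $j(E)$ is transcendental over $\F_p$.
\item If $J$ is the Jacobian of a plane quartic over $k_1$ whose
coefficients are algebraically independent over $\F_p$, then
$\CH^2(J)/\ell$ is infinite.
\item If $k_1\ne\bar\F_p$ and $m\ge3$, there is a smooth projective
$m$-fold $Y$ over $k_1$, independent of $\ell$, such that $\CH^i(Y)/\ell$
is infinite for $2\le i\le m-1$.
\end{enumerate}
\end{cor}

\begin{proof}
The Tate curve $\G_m/t^\Z$ over $\F_p((t))$ has transcendental
$j$-invariant. If $j(E)$ is also transcendental, the two curves become
isomorphic over a common algebraically closed extension of $k_1$ and
$\F_p((t))$. Thus $\CH^2(E^3)/\ell$ is infinite, by Theorem~\ref{Main} and
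\cite{Le}.

The converse in (1) is known (compare \cite[Theorem 0.2]{Sch3}); we recall
the reason. We may take $k_1=\bar\F_p$. By C.~Soul\'e \cite{So}, rational
and numerical equivalence agree up to torsion for one-cycles on a product
of curves over a finite field, so $\CH^2(E^3)$ has finite rank. By the
theorem of Merkurjev and Suslin \cite[\S18]{MS}, $\CH^2(E^3)[\ell]$ is
finite. An abelian group with these two properties is finite modulo $\ell$.

For (2), take a quartic form $\Phi$ with coefficients in $\F_p[[t]]$ which
are algebraically independent over $\F_p(t)$. The quartic
\[
X_0X_1X_2(X_0+X_1+X_2)+t\Phi=0
\]
has algebraically independent coefficients over $\F_p$. It reduces to four
rational lines in general position, so its Jacobian is totally degenerate,
and we argue as before. For (3), take $Y=E^3\times\P^{m-3}$ with $j(E)$
transcendental, and use the projective bundle formula.
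\end{proof}

The passage from cycles modulo $\ell$ to torsion cycles, by an exterior
product with a general elliptic curve, is due to Schoen \cite{Sch1}. We
give the argument in the case we need.

\begin{cor}\label{Tors}
Let $E$ and $E'$ be elliptic curves over an algebraically closed field of
characteristic $p$, with $j(E)$ and $j(E')$ algebraically independent over
$\F_p$. Then $\CH^3(E^3\times E')[\ell]$ is infinite for every prime
$\ell\ne p$.
\end{cor}

\begin{proof}
Let $k_0$ be the algebraic closure of $\F_p(j(E))$, and let $X=E^3$ over
$k_0$. A point $P$ of order $\ell$ on $E'$ gives the map
\[
\CH^2(X)/\ell\to\CH^3(X\times E')[\ell],\qquad z\mapsto z\times((P)-(0)).
\]
The source is infinite by Corollary~\ref{Cube}. The torsion subgroup of
$\CH^2(X)$ has finite image in it, by \cite[\S18]{MS}. It thus suffices to
show that, for a suitable $P$, the kernel is contained in this image.

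Chow groups inject under extensions of algebraically closed fields, and
the cycles in question are defined over the algebraic closure of
$k_0(j(E'))$. We may therefore assume that $E'$ is the Tate curve
$\G_m/t^\Z$ over an algebraic closure of $k_0((t))$. We take
$P=\pi(t^{1/\ell})$.

Suppose that $z\times((P)-(0))$ vanishes. It then vanishes over a finite
extension of $k_0((t^{1/\ell}))$, of degree $m\ge3$ over $k_0((t))$. Over
this extension, the special fiber of the minimal regular model $\sE$ of
$E'$ is a polygon of lines $D_i$, $i\in\Z/m$. The sections $0$ and $P$ meet
$D_0$ and $D_{m/\ell}$, respectively. By the localization sequence, the
class of $z\times((P)-(0))$ on $X\times\sE$ is the sum of the images of
classes in $\CH^2(X\times D_i)$. Let $b_i\in\CH^2(X)$ be their restrictions
to $X\times\{{\rm point}\}$. Intersecting with $X\times D_i$ and pushing
forward to $X$ gives
\[
\big((P-0)\cdot D_i\big)\,z=b_{i-1}-2b_i+b_{i+1}.
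\]
Multiply by $i$ and sum over $\Z/m$. We find that $(m/\ell)z$ vanishes in
$\CH^2(X)/m$. Hence $z$ is the sum of a multiple of $\ell$ and a torsion
class.
\end{proof}

\begin{rem}
In characteristic zero, Schoen \cite{Sch3} answered a question of
J.-L.~Colliot-Th\'el\`ene by showing that $\CH^2(E^3)/\ell$ is infinite for
the Fermat cubic $E$ over $\bar\Q$ and $\ell\equiv1\pmod3$. F.~Scavia
\cite{Sca} extended this to all $\ell>5$. The very general complex abelian
threefold was treated by A.~Rosenschon and V.~Srinivas \cite{RS2} for
almost all $\ell$, and by Totaro \cite{To} for all $\ell$. For products of
very general complex elliptic curves, see \cite{Sch2} and H.~Diaz
\cite{Di}; for examples over $p$-adic fields, see \cite{RS1}.

Two ideas in our proof come from this line of work. The use of the coniveau
filtration to obstruct divisibility, as in Lemma~\ref{NormLem}(1), is due
to Bloch and Esnault \cite{BE}. The use of the Ceresa cycles of isogenous
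Jacobians is due to M.~Nori \cite{No}. In \cite{Sch3}, \cite{To} and
\cite{Sca}, the coniveau filtration is controlled by reducing the variety
to characteristic $\ell$. This is not possible in characteristic $p$, and
Lemma~\ref{Dense} takes its place. The independence of the cycles, which
Nori obtains from the moduli space, comes here from comparing two
semi-norms. For this reason $X$ need not be general.

In characteristic $p$, the non-triviality of the generic Ceresa cycle is
due to N.~Fakhruddin \cite{Fa}. As for Chow groups modulo $\ell$,
T.~Geisser \cite[\S4]{Ge}, in asking about finiteness over $\bar\F_p$,
points out the absence of any example like Schoen's in characteristic $p$.
We know of no earlier example with $\ell\ne p$.
\end{rem}

\begin{rem}
Our method says nothing about $\ell=p$. It also needs a degeneration, and
so does not decide whether $\CH^i(Y)/\ell$ is finite for every smooth
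projective $Y$ over $\bar\F_p$. For the cube of an elliptic curve,
Corollary~\ref{Cube}(1) shows that this field is a true exception.
\end{rem}

\end{document}
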